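# PROPER HOLOMORPHIC EMBEDDINGS IN ARBITRARY STEIN MANIFOLDS

Claude

*Autonomous unpublished manuscript*

## 1. Results.

Throughout the paper $X$ is a connected Stein manifold of dimension $n$, and $D$ is a relatively compact, smoothly bounded, strongly pseudoconvex domain in a Stein manifold $S$ of dimension $d\ge2$.

Globevnik [Glo] showed that proper holomorphic discs pass through all points of $X$ when $n\ge2$. Forstnerič and Globevnik [FG] asked whether such discs can also miss a given hypersurface, and Drinovec Drnovšek [Dri] proved that they can. With $D$ in place of the disc, proper holomorphic *embeddings* $D\to X$ were constructed for $n\ge 2d+1$ by Dor [Dor], when $X$ is a domain of holomorphy, and by Drinovec Drnovšek and Forstnerič [DF2] in general. In this range double points disappear by general position.

For $X=\mathbb C^n$ the correct dimension is $[3d/2]+1$, by the theorem of Eliashberg and Gromov [EG] and Schürmann [Sch]. Their proof rests on the Oka principle and gives no bound on the size of the map, so it does not apply even when $X$ is a ball. We show that the factor $3/2$ is nevertheless the right one for every Stein target.

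**1.1 Theorem.** *Let $n\ge \frac32d+2$. Given a closed complex subvariety $P\subsetneq X$ and points $z_0\in D$, $x_0\in X\setminus P$, there is a proper holomorphic embedding $f\colon D\to X$ with $f(z_0)=x_0$ and $f(D)\cap P=\emptyset$.*

This goes below $2d+1$ for every $d\ge4$. As far as I know it is new already when $X$ is the ball and $P$ is empty.

**1.2 Corollary.** *Let $N(d)$ be the least integer such that every $D$ of dimension $d$ embeds properly in every Stein manifold of dimension at least $N(d)$. Then*
$$[3d/2]+1\le N(d)\le \lceil 3d/2\rceil+2.$$

The lower bound comes from Forster's examples [For]. These are Stein manifolds of dimension $d$ whose stable normal bundle has $c_{[d/2]}\ne0$, and the class remains nonzero on a large strongly pseudoconvex subdomain $D$. For a closed submanifold of $\mathbb C^{[3d/2]}$ this class would be the Euler class of the normal bundle, which is zero.

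Thus $N(d)$ is determined to within one for even $d$ and within two for odd $d$. I have not closed this gap, and the method says nothing about Riemann surfaces in $\mathbb C^2$.

Below dimension $2d+1$, the usual lifting of the boundary creates double points that no small perturbation removes. We therefore lift inside a closed submanifold $\Sigma\subset X$ of dimension $d+1$ (sections 2 and 3). The sheets can then be separated in the directions normal to $\Sigma$ by the method of [EG]. The size of the separating section is irrelevant, since any small multiple of it works equally well (section 4). Afterwards we choose a new $\Sigma$ through the new embedding and repeat.

We have no control of the topology of $\Sigma$, and this can obstruct the lifting. For that reason we carry along a path of maps which moves all of $\bar D$ far away (section 5).

We freely use Cartan's theorems, the Oka–Weil theorem, holomorphic tubular neighborhoods and Grauert's Oka principle for vector bundles; see [Hör], [F].

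## 2. Lifting families of holomorphic maps.

A *family* is a continuous map $f$ on $\bar D\times I$, where $I$ is a compact interval, such that each $f_t=f(\cdot,t)$ is holomorphic in $D$. A closed set is *holomorphically convex* if it contains the hull of each of its compact subsets.

In sections 2–4, $\Sigma$ is a Stein manifold of dimension $d+1$ with a smooth strongly plurisubharmonic exhaustion function $\rho$. In sections 2 and 3 we take $I=[0,1]$ and prove the following.

**2.1 Proposition.** *Let $A\subset\Sigma$ be closed and holomorphically convex, let $c\in\mathbb R$, and let $O\subset\Sigma$ be an open set containing $\{\rho\le c+1\}$. Let $f$ be a family in $O$ such that $f(bD\times I)\cap A=\emptyset$, $f_1$ is holomorphic near $\bar D$, and $\rho\circ f_1>c+1$ on $bD$. For every compact $L\subset D$ and $\epsilon>0$ there is a family $g$ in $O$ with $g_1=f_1$ such that*

(i) *$g(bD\times I)$ misses $A\cup\{\rho\le c\}$;*

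(ii) *$\operatorname{dist}(g(z,t),f(z,t))<\epsilon$ whenever $z\in L$ or $g(z,t)\in A$.*

Lifting by sums of peak functions goes back to Løw [Løw], Stensønes [Ste], Hakim [Hak] and Dor [Dor], and was carried out in manifolds in [DF2]. We need a version in which the function being lifted depends on the boundary point, so we give full proofs.

Embed $\Sigma$ in a Euclidean space and let $\pi$ be a holomorphic retraction of a neighborhood onto $\Sigma$. We use two results of Kerzman [Ker].

- There is a linear operator $\mathcal T$ solving $\bar\partial u=\omega$ for smooth bounded closed $(0,1)$-forms on $D$. It is bounded from $L^1$ to $L^1$ and from $L^\infty$ to $C^{1/4}(\bar D)$.
- Continuous functions on $\bar D$ that are holomorphic in $D$ are uniform limits of functions holomorphic near $\bar D$.

Using $\pi$ and a partition of unity in $t$, any family ending at $f_1$ can be approximated by *smooth families*. These are smooth in $t$, holomorphic near $\bar D$, and equal to $f_1$ for $t$ near $1$. Nearby families are joined by a short homotopy, again by means of $\pi$.

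Put $Y=O\setminus A$ and $\Lambda=bD\times I$. Let $\mathcal F$ be the set of smooth families in $O$ which satisfy (ii) and map $\Lambda$ into $Y$. These conditions say that the graph misses a certain closed set. This set contains no point $(z,t,w)$ with $z\notin L$ and $w\in Y$.

**2.2 Lemma.** *Every $x^*\in bD$ has a neighborhood $U$ with holomorphic maps $G_\nu\colon U\to\mathbb C^d$ and a constant $c_U>0$ such that $|G_\nu|\le1$ on $U\cap\bar D$, $|G_\nu|\ge c_U$ on $U\cap bD$, and $G_\nu\to0$ pointwise on $U\cap D$.*

*Proof.* In suitable coordinates near $x^*$ we have $D=\{r<0\}$ with $r$ strongly convex. For $a\in bD$ put $\ell(z,a)=\sum r_{z_i}(a)(z_i-a_i)$. Then
$$\Re\,\ell(z,a)\le \tfrac12 r(z)-\kappa|z-a|^2 \tag{2.1}$$
for some $\kappa>0$. The restriction of $\partial r$ to $bD$ is $i$ times a contact form. By Darboux's theorem we can parametrize $bD$ near $x^*=a(0)$ by $a(u)$, where $u=(u_0,u',u'')\in\mathbb R\times\mathbb R^{d-1}\times\mathbb R^{d-1}$ and $|u|<2\delta$, so that this form is $du_0+u'\cdot du''$. Hence
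$$\ell(a(u),a(v))=i\bigl(u_0-v_0+v'\cdot(u''-v'')\bigr)+q_v(u-v)+O(|u-v|^3).$$
Here $q_v$ is a complex-valued quadratic form depending smoothly on $v$, and $\Re q_0$ is negative definite by (2.1).

For $j\in\mathbb Z^{2d-1}$ and $w\in\mathbb R^{2d-1}$ set
$$e_j(w)=\exp 2\pi\bigl(i\,j'\cdot w''+q_0(w-j)\bigr).$$
For $l\in\mathbb Z^{2d-1}$ we have $e_{j+l}(w+l)=e^{2\pi i\,l'\cdot w''}e_j(w)$. If $m$ is large, the sums of the $e_j$ over the residue classes modulo $m$ have no common zero, because the term with $j$ nearest to $w$ dominates the rest of its class.

Consider $\theta=\sum c_je_j$, where $c_j\in\mathbb C^d$ depends only on $j$ modulo $m$. Since $2d-1<2d$, Sard's theorem shows that $\theta$ has no zeros for generic coefficients. As $|\theta|$ is periodic, $|\theta|\ge c_0>0$. Define
$$G_\nu(z)=\sum_{|j|\le\delta\nu}c_j\exp\bigl(2\pi\nu^2\ell(z,a(j/\nu))\bigr).$$
The points $a(j/\nu)$ are separated by a constant times $1/\nu$. So (2.1) gives $|G_\nu|\le Ce^{\pi\nu^2r}$ with $C$ independent of $\nu$.

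At $z=a(w/\nu)$ the $j$-th term equals
$$e^{2\pi i\nu w_0}\,c_j\exp\Bigl(2\pi\bigl(i\,j'\cdot w''+q_{j/\nu}(w-j)\bigr)+O(|w-j|^3/\nu)\Bigr).$$
Fix $R$ so large that the terms with $|w-j|>R$ contribute at most $c_0/8$ to both $G_\nu$ and $\theta$. The remaining terms differ from $e^{2\pi i\nu w_0}c_je_j(w)$ by $O(|w/\nu|+1/\nu)$. Thus $|G_\nu|\ge c_0/2$ on a fixed neighborhood of $x^*$ in $bD$ for large $\nu$. Divide by $C$. ♠

We use the following terms.

- A *boundary map* is a continuous map $h\colon\Lambda\to Y$ with $h(x,1)=f_1(x)$. Members of $\mathcal F$ give boundary maps by restriction.
- A *barrier* is a smooth real function $\varrho_y(w)$ of $(y,w)\in\Lambda\times Y$. The map $h$ *clears* $\varrho$ if $\varrho_y(h(y))>0$ for all $y$.
- Two boundary maps are *$\varrho$-homotopic* if they are homotopic through boundary maps which clear $\varrho$.
- A smooth path of barriers $\varrho^s$, $0\le s\le1$, is *regular* if there is a compact $C\subset Y$ such that $\varrho^s_y$ is independent of $s$ outside $C$, and $\varrho^s_y$ is noncritical and strongly plurisubharmonic at each of its zeros in $C$.

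**2.3 Proposition.** *Let $\varrho^s$ be a regular path, and let $\beta^s$ be a homotopy of boundary maps such that $\beta^s$ clears $\varrho^s$. If some member of $\mathcal F$ is $\varrho^0$-homotopic to $\beta^0$, then some member of $\mathcal F$ is $\varrho^1$-homotopic to $\beta^1$.*

*Proof.* The set $Z_0=\{(y,s,w)\colon w\in C,\ \varrho^s_y(w)=0\}$ is compact. It is disjoint from the compact set $Z_1$ of points $((x,1),s,f_1(x))$.

Cut off the vector field $-(\partial_s\varrho)\nabla\varrho/|\nabla\varrho|^2$ outside a small neighborhood of $Z_0$. Its flow consists of diffeomorphisms of $Y$, depending on $y$, which carry $\{\varrho^s_y>0\}$ to $\{\varrho^{s'}_y>0\}$ and preserve the class of boundary maps. Pulling back by this flow gives:

(∗) If $h$ is $\varrho^s$-homotopic to $\beta^s$ and clears all barriers between $s$ and $s'$, then $h$ is $\varrho^{s'}$-homotopic to $\beta^{s'}$.

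Cover $Z_0$ by finitely many boxes $B_i=(U_i\cap bD)\times V_i\times W_i$ whose closures miss $Z_1$. Here $U_i$ is as in lemma 2.2, $V_i$ is an open set of parameters $(t,s)$, and $W_i\Subset Y$ is a convex coordinate chart. By a quadratic change of coordinates we arrange that, for some $\mu>0$, on each box the real Hessian of $\varrho^s_y$ exceeds $2\mu$ and $|\partial\varrho^s_y/\partial w_{d+1}|>\mu$.

Choose smooth $\alpha_i\ge0$ with compact support in $B_i$ such that $\alpha=\sum\alpha_i$ is positive on $Z_0$. For small $\gamma>0$ the functions $\varrho-\gamma(\alpha_1+\dots+\alpha_i)$ satisfy the same bounds.

*Claim.* If $\gamma$ is small enough, the following holds for all $s$ and $i$. Put $\varrho'=\varrho^s-\gamma(\alpha_1+\dots+\alpha_{i-1})$. Every $h\in\mathcal F$ which clears $\varrho'$ is $\varrho^s$-homotopic to a member of $\mathcal F$ which clears $\varrho'-\gamma\alpha_i$.

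On $B_i$ define a linear map $e(y,w)\colon\mathbb C^d\to\mathbb C^{d+1}$ by
$$e\zeta=\Bigl(\zeta,\,-\sum_{j\le d}\zeta_j\,\varrho'_{w_j}/\varrho'_{w_{d+1}}\Bigr).$$
Its norm is at most a constant $M$. As long as $w+e\zeta\in W_i$,
$$\varrho'_y(w+e\zeta)\ge\varrho'_y(w)+\mu|\zeta|^2. \tag{2.2}$$
Take a cutoff $\kappa$ with compact support in $B_i$ which equals $1$ near $\operatorname{supp}\alpha_i$. Choose $\eta>0$ so small that displacements of $w$ by at most $2\eta M$ keep $\operatorname{supp}\kappa$ inside $B_i$, and keep $\operatorname{supp}\alpha_i$ inside $\{\kappa=1\}$. We require $\gamma\max\alpha_i\le\mu\eta^2c_{U_i}^2$. None of these choices depends on $h$.

Set $a(y)=\eta\,\kappa(y,s,h(y))\,e(y,h(y))$ on $\Lambda$. This vanishes for $t$ near $1$. Extend it smoothly to $\bar D\times I$, with support in $U_i$ and in a collar so thin that it misses $L$ and that $h+a\zeta$ stays in a compact subset of $W_i$ on $\operatorname{supp}a$ for $|\zeta|\le1$. Put $F_\nu=h+aG_\nu$ on $\operatorname{supp}a$ and $F_\nu=h$ elsewhere.

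If $\alpha_i(y,s,F_\nu(y))\neq0$, then $\kappa(y,s,h(y))=1$. So (2.2) gives
$$(\varrho'-\gamma\alpha_i)_y(F_\nu(y))\ge\varrho'_y(h(y))\qquad(y\in\Lambda),$$
and the right side has a positive minimum independent of $\nu$. By (2.2) the maps $h+\lambda aG_\nu$, $0\le\lambda\le1$, clear $\varrho'$ and hence $\varrho^s$. The graphs of the $F_\nu$ lie in a fixed compact set which misses the closed set defining $\mathcal F$.

Regard $F_\nu$ as a map into the Euclidean space containing $\Sigma$. Since $h$ and $G_\nu$ are holomorphic, $|\bar\partial_zF_\nu|\le C|G_\nu|$ on $\operatorname{supp}a$, and $\bar\partial_zF_\nu=0$ elsewhere. Hence $u_\nu(\cdot,t)=\mathcal T\bar\partial_zF_\nu(\cdot,t)$ is bounded in $C^{1/4}$ and tends to $0$ in $L^1$, uniformly in $t$. It follows that $u_\nu\to0$ uniformly. For large $\nu$, a smooth family close to $\pi(F_\nu-u_\nu)$ proves the claim.

Applying the claim for each $i$ in turn, we pass from a map clearing $\varrho^s$ to a $\varrho^s$-homotopic map clearing $\varrho^s-\gamma\alpha$. On the compact set $\{w\in C,\ \varrho\ge\gamma\alpha\}$ the function $\varrho$ is positive. So there is a $\delta>0$, independent of $s$ and of the map, such that the new map clears $\varrho^{s'}$ for $|s'-s|\le\delta$. By (∗), finitely many such steps complete the proof. ♠

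## 3. Crossing critical levels.

The next lemma enlarges an obstacle without moving its boundary near $A$. The use of holomorphic convexity to avoid a set is taken from [Dri].

**3.1 Lemma.** *Let $A\subset\Sigma$ be closed and holomorphically convex, let $c\in\mathbb R$, and let $V$ be a closed set disjoint from $A\cap\{\rho\le c+1\}$. There are smooth functions $\sigma$ and $\varphi\ge0$ on $\Sigma$ such that*

(a) *$\operatorname{supp}\varphi$ is a compact subset of $\{\rho<c+1\}\setminus A$;*

(b) *$\sigma$ is an exhaustion function, $\sigma>0$ on $V$, and $\sigma<\varphi$ on $\{\rho\le c\}$;*

(c) *$\sigma-s\varphi$ is strongly plurisubharmonic near its zero set for $0\le s\le1$;*

(d) *$0$ is a regular value of $\sigma$ and $\sigma-\varphi$ on a prescribed locally closed submanifold $M\subset\Sigma$, possibly $\Sigma$ itself.*

*Proof.* Put $\tilde\rho=4(\rho-c)-2$, so that $\{\rho\le c+1\}=\{\tilde\rho\le2\}$. By [Hör, Theorem 5.1.6] there is a smooth strongly plurisubharmonic $u$ with $u<-3$ on $A\cap\{\tilde\rho\le2\}$ and $u>0$ on $V\cap\{\tilde\rho\le2\}$.

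Let rmax be a regularized maximum which exceeds max by at most $1/2$ and equals it when the arguments differ by at least $1$. Set
$$\sigma_0=\operatorname{rmax}(u,\tilde\rho)-c',\qquad \sigma_1=\operatorname{rmax}(u-C,\tilde\rho)-c'.$$
Take $C$ so large that $\sigma_1<0$ on $\{\rho\le c\}$. Take $c'>0$ small and generic, so that $\sigma_0>0$ on $V$ and $0$ is a regular value of both functions on $M$.

The set $K=\{\sigma_1\le0\le\sigma_0\}$ is a compact subset of $\{\tilde\rho<2\}$. On $K\cap A$ we have $u<-3$ and $\tilde\rho\ge-1/2$, so $\sigma_0=\sigma_1$ near $K\cap A$. Let $\sigma=\sigma_0$, and let $\varphi$ be $\sigma_0-\sigma_1$ times a cutoff which equals $1$ near $K$ and is supported close to $K$. Then (a) and (b) hold. The zeros of $\sigma-s\varphi$ lie in $K$, and near $K$ this function equals $(1-s)\sigma_0+s\sigma_1$. This gives (c) and (d). ♠

Suppose that $M\cap\operatorname{supp}\varphi$ is compact. Where $\varphi=0$ we also have $d\varphi=0$. So by (d) the critical zeros of the functions $(\sigma-s\varphi)|_M$ form a compact subset of $\{0<\sigma<\varphi\}$, and they are the critical points of $\sigma/\varphi$ there.

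A small perturbation of $\sigma$ near this set makes them nondegenerate, with distinct values of $s$, and leaves the sets $\{\sigma>0\}$ and $\{\sigma>\varphi\}$ unchanged. By (c) their indices are at most $\dim_{\mathbb C}M$ when $M$ is complex. Morse theory then gives:

(3.1) *Up to deformation retraction, $M\cap\{\sigma\le\varphi\}$ is obtained from $M\cap\{\sigma\le0\}$ by attaching finitely many cells of dimension at most $\dim_{\mathbb C}M$.*

*Proof of proposition 2.1.* Approximate $f$ by some $h\in\mathcal F$. Apply lemma 3.1 with $V=h(\Lambda)$ and $M=\Sigma$, and put $\beta(x,t)=f_1(x)$. The homotopy $h(x,\max\{s,t\})$ shows that $h$ is $\sigma$-homotopic to $\beta$. Moreover, $\beta$ misses $\operatorname{supp}\varphi$, so it clears every barrier which agrees with $\sigma$ outside $\operatorname{supp}\varphi$.

Call a barrier $\varrho$ *attainable* if some member of $\mathcal F$ is $\varrho$-homotopic to $\beta$. We know that $\sigma$ is attainable, and it suffices to show that $\sigma-\varphi$ is.

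Perturb $\sigma$ as above. By a further $C^2$-small perturbation, we may assume that at each critical zero $q$ the corresponding function $\varrho=\sigma-s\varphi$ equals its quadratic Taylor polynomial near $q$. In suitable holomorphic coordinates $w_j=x_j+iy_j$ centered at $q$,
$$\varrho=Q(v)-|u|^2,\qquad u=(x_1,\dots,x_l).$$
Here $v$ denotes the remaining real coordinates, and $Q$ is a positive definite diagonal form whose coefficients of $y_1^2,\dots,y_l^2$ exceed some $\mu>1$. The function $Q(v)-H(|u|^2)$ is strongly plurisubharmonic whenever
$$H''\ge0,\qquad H'(x)+2xH''(x)<\mu. \tag{3.2}$$

Proposition 2.3 applies between the critical values of $s$. It remains to pass from $\varrho+\delta\varphi$ to $\varrho-\delta\varphi$ for some small $\delta>0$.

Let $\chi$ be a cutoff in the chart which equals $1$ on a neighborhood $U$ of $q$ and has support in $\{\varphi>0\}$. For small $\delta$, the linear paths from $\varrho\pm\delta\varphi$ to $\varrho\pm\delta\chi$ are regular. Indeed, each function on them has just one critical point near $q$, and its critical value is comparable to $\pm\delta$. So we must pass from $\varrho+\delta\chi$ to $\varrho-\delta\chi$.

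We use the standard handle function; compare [DF2]. Choose $H_1$ satisfying (3.2), with $H_1=0$ on $[0,1]$, $0\le H_1'\le1$, and $H_1'=1$ for large arguments. Such a function exists because $H_1'$ may be a slowly varying function of $\log x$. Put $H_\delta(x)=\delta H_1(x/\delta)$, which also satisfies (3.2), and
$$\tau=\varrho+\chi\cdot\bigl(|u|^2-H_\delta(|u|^2)\bigr).$$

For $0<\eta\le\delta$, the linear path from $\tau-\eta\chi$ to $\varrho-\delta\chi$ is regular. In $U$ its members have the form $Q(v)-H(|u|^2)$ with $H>0$ satisfying (3.2), so $v\ne0$ at their zeros. At their zeros in $\operatorname{supp}\chi\setminus U$, the quantity $|u|$ is bounded below independently of $\delta$. Near such zeros they equal $\varrho$ plus a constant of size $O(\delta)$ times $\chi$.

It is therefore enough to prove that $\tau-\eta\chi$ is attainable for small $\eta$, given that $\varrho+\delta\chi$ is.

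Let $\Omega=Y\cap\{\varrho+\delta\chi>0\}$ and $E=\{v=0,\ |u|^2<\delta\}$. Since $x-H_\delta(x)\ge\delta$ for $x\ge\delta$, we have $\{\tau\le0\}\cap\Omega\subset E$. Near $E$ we have $\tau=Q(v)$ and $\chi=1$.

Fix a Kähler form $\omega$ on $\Sigma$ which is a multiple of the Euclidean form near $q$. It is obtained from any Kähler form by taking the regularized maximum of a local potential with a small multiple of $|w|^2+\text{const}$. For small $\delta$ the disc $E$ is $\omega$-isotropic.

By assumption there is a smooth homotopy of boundary maps $\beta^s\colon\Lambda\to\Omega$ from $\beta^0=\beta$ to the restriction $\beta^1$ of a member of $\mathcal F$. Choose Hamiltonians, smooth in $(y,s)$ and supported in a fixed compact set $C\subset\Omega$, whose vector fields at $\beta^s(y)$ equal $\partial_s\beta^s(y)$. Their flows $\psi_y^s$ preserve $\omega$ and satisfy $\psi^s_y(\beta(y))=\beta^s(y)$. Define
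$$\varrho^s_y=(\tau-\eta\chi)\circ(\psi^s_y)^{-1}.$$

We claim that this path is regular for small $\eta$. It is independent of $s$ outside $C$. As $\eta\to0$, its zeros in $C$ approach $\psi^s_y(E\cap C)$, uniformly in $(y,s)$. Near that set the barrier equals $Q(v)\circ(\psi^s_y)^{-1}-\eta$, so its zeros are noncritical.

Along $\psi^s_y(E)$ the real Hessian of this function is positive semidefinite, and its kernel is the tangent space of $\psi^s_y(E)$. That space is isotropic, so it contains no complex line. The Levi form is therefore positive definite there, and by compactness also nearby. This proves the claim.

Since $\varrho^s_y(\beta^s(y))=\sigma(\beta(y))>0$, the map $\beta^s$ clears $\varrho^s$. Proposition 2.3, applied from $s=1$ to $s=0$, shows that $\varrho^0=\tau-\eta\chi$ is attainable. ♠

## 4. Separating the sheets.

From now on $n\ge\frac32d+2$. Put $k=n-d-1$, so that $2k\ge d+2$. We shrink $S$ so that $\bar D$ is holomorphically convex in $S$ and is a deformation retract of $S$. Since $n-1\ge[3d/2]+1$, by [EG, Sch] we may regard $S$ as a closed submanifold of $\mathbb C^{n-1}$, of codimension $k$. Then $S\times\mathbb C\subset\mathbb C^n$.

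**4.1 Proposition.** *Let $\Sigma\subset X$ be a closed complex submanifold of dimension $d+1$. Let $J\subset\mathbb C$ be a closed disc with a segment attached at one end, and put $Q=\bar D\times J$. Let $g\colon Q\to\Sigma$ be continuous, holomorphic in $z\in D$, and holomorphic in $t$ in the interior of $J$. Assume that $g^*TX$ is trivial and that $g^*T\Sigma\cong T(S\times\mathbb C)|_Q$.*

*Then $g$ can be approximated uniformly on $Q$ by holomorphic maps $G$, from a neighborhood of $Q$ in $S\times\mathbb C$ to $X$, with the following property. There is a holomorphic map $\Phi\colon X\to\mathbb C^n$ which is locally biholomorphic along $G(Q)$ and satisfies $\Phi\circ G=\mathrm{id}$.*

We use this case of the Oka principle of Gromov [Gro], proved by Forstnerič and Prezelj [FP]; see also [F, Chapter 6].

*Let $\mathcal B$ be a closed complex subvariety of a holomorphic vector bundle over a Stein manifold. Suppose that its fibers are complex cones of codimension at least two. If there is a continuous section avoiding $\mathcal B$, then there is a holomorphic one.*

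The following lemma adapts the central argument of [EG] to a general base.

**4.2 Lemma.** *Let $m=d+1$, and let $\varpi\colon Z\to\Sigma$ be a finite holomorphic map from an $m$-dimensional manifold. Assume that for each $i$ the set where $d\varpi$ has corank $i$ has dimension at most $m-i^2$. Let $\mathcal N\to\Sigma$ be a holomorphic vector bundle of rank $k$. Then for each $c$ there is a holomorphic section $h$ of $\varpi^*\mathcal N$ over $Z_c=\{\rho\circ\varpi<c\}$ which embeds $Z_c$ in the total space of $\mathcal N$.*

*Proof.* The sheaf $\mathcal A=\varpi_*\mathcal O_Z$ is locally free, so it is a bundle of finite-dimensional algebras. Sections of $\varpi^*\mathcal N$ correspond to sections of $\mathcal E=\mathcal A\otimes\mathcal N$.

Let $\mathcal B\subset\mathcal E$ consist of the elements whose $k$ components, in a local frame of $\mathcal N$, fail to generate the algebra $\mathcal A_s$, $s\in\Sigma$. This set is defined by the vanishing of minors, so it is a closed subvariety, and its fibers are cones. An element $h\in\mathcal E_s$ lies outside $\mathcal B$ exactly when it separates the points of $\varpi^{-1}(s)$ and its differential is injective on $\ker d\varpi$ at each of them. So we need a holomorphic section avoiding $\mathcal B$.

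Failure to separate two points has codimension $k\ge2$. Failure of injectivity at a point of corank $i$ has codimension $k-i+1$. This is at least $2$, since $i^2\le m\le2k-1<k^2$. By the Oka principle it suffices to find a continuous section avoiding $\mathcal B$.

We prove the following by induction on $\dim Y$: for every closed subvariety $Y\subset\Sigma$ and every $c$, such a section exists near $Y\cap\{\rho\le c\}$.

Choose a nowhere dense subvariety $Y'\subset Y$ such that $M=Y\setminus Y'$ is smooth, $\varpi^{-1}(M)\to M$ is a covering, and the corank of $d\varpi$ is locally constant on $\varpi^{-1}(M)$. Locally over $M$, taking values and differentials along $\ker d\varpi$ on all sheets is a surjective map of vector bundles.

Hence $\mathcal E\setminus\mathcal B$ is a fiber bundle over $M$. Its fiber is homotopy equivalent to the product of a configuration space of distinct points in $\mathbb C^k$ and of Stiefel manifolds of $i$-frames in $\mathbb C^k$, one for each sheet of corank $i\ge1$. These factors are $(2k-2)$-connected and $(2k-2i)$-connected, respectively.

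Consider a component of $M$ of dimension $e$. Then $e-1\le m-1\le2k-2$. If a sheet over it has corank $i$, then
$$e-1\le m-1-i^2\le2k-2-i^2\le2k-2i.$$
So the fiber over this component is $(e-1)$-connected.

By induction we have a section on an open set $U\supset Y'\cap\{\rho\le c+1\}$. Apply lemma 3.1 with $A=Y'$ and $V=\Sigma\setminus U$. The section is defined on $\{\sigma\le0\}$. By (3.1), applied to each component of $M$, and by obstruction theory, its restriction to $Y\cap\{\sigma\le0\}$ extends to $Y\cap\{\sigma\le\varphi\}$. This compact set contains $Y\cap\{\rho\le c\}$. Since $\mathcal B$ is closed, the section extends to a neighborhood. ♠

*Proof of proposition 4.1.* By the approximation theorems of Kerzman and Mergelyan and the retraction $\pi$, we may assume that $g$ is holomorphic near $\bar W$. Here $W\subset S\times\mathbb C$ is a Stein neighborhood of $Q$, homotopy equivalent to $Q$, whose closure is compact and holomorphically convex. It has the homotopy type of a $d$-dimensional complex.

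*Completion to a finite map.* Embed $S\times\mathbb C$ as a closed submanifold of $\mathbb C^N$, with coordinates $w$, and let $j=(g,\mathrm{id})\colon W\to\Sigma\times\mathbb C^N$ be the graph map. By the hypothesis on $g^*T\Sigma$, the normal bundle of $j$ is stably trivial. Its rank is $N>d$, so it is trivial. Thus a tubular neighborhood of $j(W)$ carries a holomorphic submersion $F_0$ to $\mathbb C^N$ with zero set $j(W)$.

Graphs over holomorphically convex compact sets are holomorphically convex. After shrinking $W$ slightly, we can therefore approximate $F_0$, on a fixed neighborhood of $j(\bar W)$, by a map $F_1$ which is polynomial in $w$ of degree less than some $M\ge2$, with coefficients in $\mathcal O(\Sigma)$. Put
$$F=F_1+\epsilon\,(w_1^M,\dots,w_N^M)+a+Bw,\qquad Z=\{F=0\},$$
where $\epsilon\ne0$, $a\in\mathbb C^N$ and the matrix $B$ are small.

The leading terms make the projection $\varpi\colon Z\to\Sigma$ finite. The pair $(F,\partial_wF)$ is a submersive function of $(a,B)$. So for generic $(a,B)$ it is transverse to $\{0\}\times\{\text{corank}=i\}$ for all $i$. Then $Z$ is a manifold satisfying the hypothesis of lemma 4.2.

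In the tubular neighborhood, $Z$ is a small graph over $j(W)$. This gives an embedding $j'\colon W\to Z$ with $\varpi\circ j'$ close to $g$. Intersecting $Z$ with a fixed small holomorphically convex neighborhood of $j(Q)$, we get a compact $\mathcal O(Z)$-convex set $C$ with $j'(Q)\subset C\subset j'(W)$.

*Separation.* Let $\mathcal N$ be the normal bundle of $\Sigma$ in $X$, and identify a neighborhood of its zero section with a neighborhood of $\Sigma$. Let $\rho$ be the restriction of a strongly plurisubharmonic exhaustion function of $X$, also denoted $\rho$, and choose $c$ with $\varpi(j'(W))\Subset\{\rho<c\}$.

Lemma 4.2 gives a section $h$ over $Z_{c+2}$. For small $\lambda>0$, the section $\lambda h$ defines an embedding $\iota\colon Z_{c+1}\to X$ which is uniformly close to $\varpi$. Its image meets the Runge domain $\{\rho<c\}$ in a closed submanifold. Hence $\iota(C)$ is $\mathcal O(X)$-convex. The map $G_0=\iota\circ j'$ embeds $W$ in $X$ and is close to $g$ on $Q$.

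*The left inverse.* Since $G_0^*TX$ is trivial, the normal bundles of $G_0(W)$ in $X$ and of $W$ in $\mathbb C^n$ are stably isomorphic. They have rank $k$ over a complex of dimension $d\le2k$, so they are isomorphic, also holomorphically.

Thus $G_0^{-1}$ extends to a biholomorphic map between tubular neighborhoods of $G_0(W)$ and $W$. Approximate this map near $\iota(C)$ by a holomorphic map $\Phi\colon X\to\mathbb C^n$. Let $G$ be the restriction to $S\times\mathbb C$, near $Q$, of the branch of $\Phi^{-1}$ close to $G_0$. ♠

## 5. Construction of the proper embedding.

In this section we prove theorem 1.1. Fix a smooth strongly plurisubharmonic exhaustion function $\rho$ on $X$ and a complete metric. Each set $\{\rho\le a\}\cup P$ is holomorphically convex: to separate an outside point, multiply a function vanishing on $P$ by a high power of a function separating the point from $\{\rho\le a\}$.

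**A ray to infinity.** Since $n\ge3$, there is a properly embedded holomorphic disc in $X$ with center $x_0$ [DF1, Theorem 1.1]. It meets $P$ in a countable set, so after a rotation the radius $[0,1)$ misses $P$.

Extend the function $\zeta/(1-\zeta)$ from the disc to some $p\in\mathcal O(X)$. The normal bundle of the disc is trivial. So there is a holomorphic $\xi\colon X\to\mathbb C^{n-1}$ which vanishes on the disc and such that $(p,\xi)$ is locally biholomorphic along it. Then $(p,\xi)$ is biholomorphic on a neighborhood of the radius, and $p$ maps the radius onto $[0,\infty)$.

Let $B$ be the unit ball of $\mathbb C^{n-1}$. For a sufficiently small continuous function $r(t)>0$, the equations
$$p(\chi_t(w))=t,\qquad \xi(\chi_t(w))=r(t)\,w$$
define embeddings $\chi_t\colon\bar B\to X\setminus P$ for $t\ge0$. They satisfy $\chi_0(0)=x_0$, and $\min\rho\circ\chi_t\to\infty$ as $t\to\infty$.

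A pair $(\Psi,f)$ consisting of a holomorphic map $\Psi\colon X\to\mathbb C^{n-1}$ and a family $f\colon\bar D\times[0,T]\to X\setminus P$ is *admissible at level $a$* if the following hold.

(i) $\Psi\circ f_t=\mathrm{id}_{\bar D}$, $\Psi$ is a submersion along $f_t(\bar D)$, and $f_0(z_0)=x_0$.

(ii) $\rho\circ f_t>a$ on $bD$ for all $t$.

(iii) $\Re(p\circ f_t)<T$ for $t<T$.

(iv) There is a $\delta>0$ such that for $T-\delta\le t\le T$ we have $f_t(\bar D)\subset\chi_t(B)$, and $(\Psi,p)$ is locally biholomorphic along $f_t(\bar D)$. Moreover, $\rho\circ\chi_t>a$ for all $t\ge T-\delta$.

By (i), $f_0$ is an embedding. An admissible pair at a level $a<\min\rho$ is given by $T=1$ and
$$\Psi=z_0+C\xi,\qquad f_t(z)=\chi_t\bigl((z-z_0)/(Cr(t))\bigr),$$
with $C$ large.

**5.1 Lemma.** *Let $(\Psi,f)$ be admissible at level $a$, and let $L\subset D$ be a compact set such that $\rho\circ f_0>a$ on $\bar D\setminus\mathring L$. Given $c>a$ and $\epsilon>0$, there is a pair $(\Psi',f')$, admissible at level $c$, such that $\operatorname{dist}(f'_0,f_0)<\epsilon$ on $L$ and $\rho\circ f'_0>a$ on $\bar D\setminus\mathring L$.*

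*Proof.* Choose $T_1>T$ such that $\rho\circ\chi_t>c+1$ for $t\ge T_1$. Choose an open set $O\Subset X$ containing $\{\rho\le c+1\}$, the image of $f$, and $\chi_t(\bar B)$ for $t\le T_1$. Then choose $T'>T_1+2$ such that $\Re p<T'-1$ on $O$.

*Step 1: prolonging the family.* Let $E\subset\{\Re p\le T\}$ be a compact set which contains a neighborhood of $f(\bar D\times[0,T-\delta])$ and all $\chi_t(\bar B)$ with $T-\delta\le t\le T$. Let $R\supset p(E)$ be a closed rectangle whose right side contains $T$.

Approximate $\Psi\circ\chi_T$ on $\bar B$ by a polynomial map $\Pi$. Let $\eta$ be a continuous function on $R\cup[T,T']$, with values in $[0,1]$, which vanishes on $R$ and equals $1$ except on $R$ and a very short interval starting at $T$. Extend $1/r$ from $[T,T']$ to $R$ as a constant. By Mergelyan's theorem, approximate $\eta$ and $1/r$ on $R\cup[T,T']$ by polynomials $\tilde\eta$ and $\tilde r$. Put
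$$\tilde\Psi=(1-\tilde\eta(p))\,\Psi+\tilde\eta(p)\,\Pi\bigl(\tilde r(p)\,\xi\bigr).$$
Then $\tilde\Psi$ is as close as we wish to $\Psi$ on $E$. Also, $\tilde\Psi\circ\chi_t$ is as close as we wish to $\Psi\circ\chi_{\min\{t,T\}}$ for $T-\delta\le t\le T'$. After adding a small generic constant, $\tilde\Psi$ is transverse to $S$. So $\Sigma=\tilde\Psi^{-1}(S)$ is a closed submanifold of $X$ of dimension $d+1$.

Near $f(\bar D\times[0,T-\delta])$, the manifold $\Sigma$ is a small graph over $\Psi^{-1}(S)$. This part of $f$ therefore carries over to a nearby family in $\Sigma$.

For $T-\delta\le t\le T'$, condition (iv) and the inverse function theorem give maps $\tilde f_t\colon\bar D\to\chi_t(B)$, continuous in $t$, such that $\tilde\Psi\circ\tilde f_t=\mathrm{id}$ and $(\tilde\Psi,p)$ is locally biholomorphic along them. At $t=T-\delta$ the two constructions give nearby maps into this graph, and we join them by a short path.

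After a slight reparametrization we have a family $\tilde f\colon\bar D\times[0,T']\to\Sigma\setminus P$. It satisfies (ii), it lies in $O$ for $t\le T_1$, and $\tilde f_0$ is uniformly close to $f_0$.

*Step 2: lifting in $\Sigma$.* Apply proposition 2.1 in $\Sigma$ to $\tilde f$ on the interval $[0,T_1]$, with $A=\Sigma\cap(\{\rho\le a\}\cup P)$ and the open set $\Sigma\cap O$. Continue the resulting family $g$ by $\tilde f_t$ for $T_1\le t\le T'$. If the error in proposition 2.1 (ii) is small enough, then

- $g$ misses $P$, and $\rho\circ g_t>c$ on $bD$ for all $t$;
- $g_0$ is close to $f_0$ on $L$ and at $z_0$ (enlarge $L$ in proposition 2.1 to contain $z_0$);
- $\rho\circ g_0>a$ on $\bar D\setminus\mathring L$;
- $\Re(p\circ g_t)\le\max\{T'-1,t\}$.

For $t$ near $T'$, the map $g$ is a branch of $(\tilde\Psi,p)^{-1}$. Hence it extends holomorphically in $t$ to a closed disc $|t-T'|\le\delta'<1/2$. Let $J$ be the union of this disc and $[0,T']$, and put $Q=\bar D\times J$.

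The set $Q$ deformation retracts onto $\bar D\times\{T'\}$. Along the image of that set, $(\tilde\Psi,p)$ trivializes $TX$ and identifies $T\Sigma$ with $T(S\times\mathbb C)$. So $g$ satisfies the hypotheses of proposition 4.1.

*Step 3: a new embedding.* Proposition 4.1 gives $G$ and $\Phi$, with $G$ as close to $g$ on $Q$ as we wish. In particular $G(z_0,0)$ is close to $x_0$.

Compose short-time flows of finitely many holomorphic vector fields spanning $T_{x_0}X$. This gives an injective holomorphic map $\Theta$, close to the identity on a large sublevel set of $\rho$ fixed in advance, with $\Theta(G(z_0,0))=x_0$. Approximate $\Phi\circ\Theta^{-1}$ near $\Theta(G(Q))$ by a global holomorphic map taking $x_0$ to $(z_0,0)$, and pass to its local inverse. We may thus assume that $G(z_0,0)=x_0$.

Let $\Psi'$ consist of the first $n-1$ components of $\Phi$. Then $\Psi'(G(z,t))=z$, and $\Psi'$ is a submersion along $G(Q)$.

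*Step 4: restoring the end.* For $|t-T'|\le\delta'$, the function $p(G(z,t))$ is close to $t$. So for $|t-T'|\le\delta'/2$ there is a unique $\tau(z,t)$ near $t$, holomorphic in $(z,t)$, with $p(G(z,\tau(z,t)))=t$. The $t$-derivative of $p\circ G$ does not vanish at these points.

Let $\kappa(t)\in[0,1]$ be continuous, equal to $0$ for $t\le T'-\delta'/2$ and to $1$ for $t\ge T'-\delta'/4$. Define
$$f'_t(z)=G\bigl(z,\ t+\kappa(t)(\tau(z,t)-t)\bigr),\qquad 0\le t\le T'.$$
Condition (i) holds by step 3. For $t\ge T'-\delta'/4$, the map $f'_t$ has values in $\{p=t\}$ and is close to $\tilde f_t$, so its image lies in $\chi_t(B)$. There $(\Psi',p)$ is locally biholomorphic, because $p$ has nonzero derivative along the fibers $G(z,\cdot)$ of $\Psi'$. This gives (iv) at level $c$, and also (iii) for these $t$.

All the remaining requirements are open conditions which $g$ satisfies. They hold for $f'$ if $G$ is close enough to $g$. ♠

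*Proof of theorem 1.1.* Start from the admissible pair given above, at level $a_0$, and put $a_j=a_0+j$. We construct admissible pairs at the levels $a_j$. Write $F_j$ for the map at $t=0$ of the $j$-th family.

Given $F_j$, choose a compact set $L_j\subset D$ which contains $L_{j-1}$ in its interior and satisfies $\rho\circ F_j>a_j$ on $\bar D\setminus\mathring L_j$. We take these sets so that they exhaust $D$.

Choose $\epsilon_j\le\epsilon_{j-1}/2$ so small that every holomorphic map $F$ within $2\epsilon_j$ of $F_j$ on $L_j$ has these properties: it is an embedding on $L_{j-1}$, it misses $P$ on $L_j$, and $|\rho\circ F-\rho\circ F_j|<1$ on $L_j$. Lemma 5.1 gives the next pair, with
$$\operatorname{dist}(F_{j+1},F_j)<\epsilon_j\ \text{ on }L_j,\qquad \rho\circ F_{j+1}>a_j\ \text{ on }\bar D\setminus\mathring L_j.$$

The sequence $F_j$ converges, uniformly on compacts in $D$, to a holomorphic map $f$ which is within $2\epsilon_j$ of $F_j$ on $L_j$. Hence $f$ is an injective immersion, $f(z_0)=x_0$, and $f(D)\cap P=\emptyset$. On $L_{j+1}\setminus L_j$ we have $\rho\circ f>a_j-1$, so $f$ is proper. ♠
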